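# Optimality of Discounted Empirical Revenue Maximization for Selling Multiple Items

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many samples a seller needs in order to sell $d$ items to one buyer almost optimally. The benchmark is the best mechanism, with lotteries allowed, and the learned mechanism must be exactly incentive compatible. First, we show that for independent item values $\tilde O(d/\epsilon^2)$ samples suffice to come within $\epsilon$ of the optimal revenue, and that $\Omega(d/\epsilon^2)$ are necessary for a unit-demand buyer. The best earlier bound known to us was $\tilde O(d/\epsilon^4)$. Second, for arbitrarily correlated values we prove that the minimax regret from $n$ samples is of exact order $n^{-1/d}$ for every $d\ge3$, and of order $n^{-1/2}$ up to logarithms for $d=2$. Both rates are attained by computing the empirically optimal menu and lowering all of its prices by a common factor. The proofs adapt the $L_1$ chaining method that Kur, Dagan and Rakhlin developed for log-concave maximum likelihood.

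## 1 Introduction

A seller offers $d$ items to a buyer whose values $x\in[0,1]^d$ have an unknown law $P$. The feasible allocations form a compact convex set $Q$ with
$$0\in Q\subseteq\Delta_d:=\Big\{q\in\mathbb R^d: q\ge0,\ \sum_i q_i\le1\Big\}.$$
A unit-demand buyer corresponds to $Q=\Delta_d$. An additive buyer, scaled so that the grand bundle is worth at most one, corresponds to $Q=[0,1/d]^d$.

A *menu* is a compact set $M\subset Q\times[0,\infty)$ containing $(0,0)$. The buyer takes an entry $(q,p)$ that maximizes $\langle q,x\rangle-p$, breaking ties toward the highest price, and pays $t_M(x)\in[0,1]$. Menus are the usual description of incentive compatible, individually rational mechanisms for one buyer. Write
$$\mathrm{Rev}(M,P)=\int t_M\,dP,\qquad \mathrm{Rev}(P)=\sup_M \mathrm{Rev}(M,P).$$
The seller observes $n$ independent draws from $P$ and wants a menu whose revenue is close to $\mathrm{Rev}(P)$.

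For one item, the sample complexity is of order $\epsilon^{-2}$. For several items, the standard approach discretizes at a single scale and applies a uniform bound to the resulting finite problem. This leads to the equations
$$\sqrt{\frac{d\,\epsilon^{-2}}{n}}\asymp\epsilon\quad\text{(independent values)},\qquad \sqrt{\frac{\epsilon^{-d}}{n}}\asymp\epsilon\quad\text{(correlated values)}.\tag{1}$$
Their solutions are $n\asymp d\epsilon^{-4}$ and $n\asymp\epsilon^{-(d+2)}$. To our knowledge, the correct exponents have remained open in both cases.

A similar gap once existed in log-concave density estimation. Carpenter et al. [4] approximated convex sets by polytopes at a single scale and obtained the rate $n^{-2/(d+3)}$, up to logarithms. Kur, Dagan and Rakhlin [15] reached the optimal exponent $2/(d+1)$ by chaining over level sets. Their key observation is that a bounded increment of $L_1$ size $\delta$ has variance $O(\delta)$. If the increments at that scale have complexity $L(\delta)$, they contribute only
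$$\sqrt{\frac{\delta\,L(\delta)}{n}}+\frac{L(\delta)}{n}.\tag{2}$$

We bring this idea to revenue maximization. The obstacle is that [15] controls $L_1$ sizes through a bound on the density, whereas $P$ here is arbitrary. We obtain that control from the optimality of the empirical menu instead. The result is a saving of two powers of $1/\epsilon$ in each equation of (1), and we prove that no further power can be saved.

## 2 Main Results

Let $\mathcal P_d$ be the set of all laws on $[0,1]^d$, and let $\mathcal P_d^\otimes$ be the set of product laws. The regret of a possibly randomized learner $\bar M$ over a class $\mathcal P$ is
$$\mathcal R_n(\bar M,\mathcal P)=\sup_{P\in\mathcal P}\big\{\mathrm{Rev}(P)-\mathbb E\,\mathrm{Rev}(\bar M,P)\big\}.$$
Throughout, $n\ge2$. The letters $c,C$ denote positive absolute constants that may change between occurrences, and subscripts indicate dependence on parameters.

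For $0<\delta\le1/2$, let $M^\delta$ be the menu $M$ with every price multiplied by $1-\delta$. Given an empirical law $\mu$, *discounted empirical revenue maximization* returns $\widehat M=M^\delta$, where $M$ is optimal for $\mu$. Since $\mu$ has finite support, such an $M$ exists and solves a finite-dimensional convex program. We fix any measurable choice.

Our first result concerns independent values. Here $\mu$ is the product of the $d$ empirical marginals.

**Theorem 1.** *For every $d\ge1$ and every $Q$, with a discount $\delta\asymp\min\{1,\sqrt{d\log n/n}\}$,*
$$\mathcal R_n(\widehat M,\mathcal P_d^\otimes)\le C\sqrt{\frac dn}\,(\log n)^{3/2}.$$
*Furthermore, for the unit-demand buyer,*
$$\inf_{\bar M}\mathcal R_n(\bar M,\mathcal P_d^\otimes)\ge c\min\Big\{1,\sqrt{\frac dn}\Big\}.$$

**Remark 1.** Up to logarithms, the sample complexity for a unit-demand buyer is therefore $d/\epsilon^2$. The exponent of $\epsilon$ is optimal for every $Q\neq\{0\}$, since setting all values but one to zero leaves the case $d=1$. For an unscaled additive buyer, the theorem gives $\tilde O(d^3/\epsilon^2)$ samples. We do not claim that this power of $d$ is optimal.

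The second result allows arbitrary correlation. Here $\mu$ is the usual empirical measure $P_n$.

**Theorem 2.** *Assume that $Q$ has nonempty interior, and take $\delta\asymp n^{-1/d}$. For $d\ge3$,*
$$c_Q\,n^{-1/d}\le\inf_{\bar M}\mathcal R_n(\bar M,\mathcal P_d)\le\mathcal R_n(\widehat M,\mathcal P_d)\le C_d\,n^{-1/d}.$$
*For $d=2$, the same holds with lower bound $c_Q\,n^{-1/2}$ and upper bound $Cn^{-1/2}\log^2n$.*

**Remark 2.** Theorem 2 covers both additive and unit-demand buyers. We do not determine the logarithmic factors in Theorem 1 or in the case $d=2$, and we do not treat several buyers.

The upper bounds rest on two lemmas, proved in Section 8. We write $\mu f=\int f\,d\mu$. For a menu $M$, define
$$v_r(x)=\max_{(q,p)\in M}\{\langle q,x\rangle-rp\},\qquad T_\delta=\frac{v_{1-\delta}-v_1}{\delta}.\tag{3}$$
The function $T_\delta$ is a smoothed payment, and it is a difference of convex functions.

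**Lemma 1.** *Let $0<\delta\le\delta'\le1/2$.*

1. *We have $t_M\le T_\delta\le T_{\delta'}\le2$ and $t_{M^\delta}\ge(1-\delta)T_\delta$.*
2. *If $M$ is optimal for $\mu$, then $\mu(T_\delta-t_M)\le2\delta$.*

The next lemma is a version of the chaining bound in [15, Lemma 1] for functions of small empirical mass. Let $\mathcal N(\mathcal G,\eta)$ denote the covering number in the supremum norm.

**Lemma 2.** *Let $\mathcal G$ be a class of measurable functions with values in $[0,2]$. Set $\eta_k=2^{-k}$ and $L_k=1+\log\mathcal N(\mathcal G,\eta_k)$. For every law $P$, every $\delta>0$ and every integer $K\ge0$,*
$$\mathbb E\sup_{g\in\mathcal G,\ P_ng\le\delta}|P_ng-Pg|\le2\eta_K+C\sum_{k=0}^K\left(\sqrt{\frac{\eta_k\min\{\eta_k,\delta\}L_k}{n}}+\frac{\eta_kL_k}{n}\right).$$

## 3 Prior Work

**One parameter per buyer.** Following Cole and Roughgarden [6], nearly tight sample bounds were found for one buyer by Huang, Mansour and Roughgarden [14] and for several buyers by Guo, Huang and Zhang [12]. The latter work uses a strong form of revenue monotonicity. With two or more items, optimal revenue is not monotone in the values, as Hart and Reny [13] showed.

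**Independent items.** Gonczarowski and Weinberg [9] proved that polynomially many samples suffice to approach the optimal multi-item revenue. Guo, Huang, Tang and Zhang [11] improved the polynomial. They showed that $\tilde O(dk/\epsilon^2)$ samples suffice for any bounded problem on a product of $d$ marginals with $k$ atoms each. For one buyer, rounding to mesh $\epsilon^2$ then gives $\tilde O(d/\epsilon^4)$ in our normalization. This is the closest earlier result, and we borrow its use of Hellinger tensorization. Both papers also treat several buyers. Teng and Wang [17] obtained nearly tight bounds for a unit-demand buyer when the benchmark is restricted to deterministic item prices.

**Correlated items.** Dughmi, Han and Nisan [8] showed that the number of samples must be exponential in $d$. For fixed $d$, near-optimal menus can be drawn from a class of log-cardinality $\tilde O_d(\epsilon^{-d})$, which gives the second equation in (1). We know of no earlier result that determines the exponent of $\epsilon$.

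**Borrowed tools.** Lowering all prices by a common factor is a standard device, usually attributed to Nisan; see [1, 5]. The unbiased rounding in Section 6 is the one used in dual quantization [16]. The optimality certificates in our lower bounds are elementary instances of the duality methods of [3, 7].

## 4 Discussion: optimality in place of a density bound

Uniform convergence over all menus fails when $d\ge2$. Take $Q=\Delta_d$, and let $P$ be uniform on the positive part of the unit sphere. For each observation $X_i$, offer the allocation $X_i/\sqrt d$ at price $1/\sqrt d$. Every observed type pays $1/\sqrt d$, while a fresh type almost surely buys nothing.

The first part of Lemma 1 lets us replace the payment by $T_\delta$, at a cost of $O(\delta)$. Classical chaining for convex functions then gives the upper bound of Theorem 2 when $d\ge5$. For $d\le3$, however, dividing the resulting $n^{-1/2}$ bound by $\delta$ yields only $n^{-1/4}$. The same loss occurs for independent values.

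The second part of Lemma 1 removes this loss. If much empirical mass sat just short of buying a more expensive entry, a small discount would raise revenue. An optimal menu admits no such improvement, so
$$g=T_{2\delta}-T_\delta\ge0\qquad\text{satisfies}\qquad\mu g\le4\delta.$$
Consequently, the level set $\{g>\eta\}$ has mass at most $4\delta/\eta$. The layer of $g$ at height $\eta$ then has second moment $O(\eta\delta)$, and the mechanism behind (2) applies.

## 5 Preliminaries and notation

Let $\mathcal V$ be the class of buyer utilities $u_M(x)=\max_{(q,p)\in M}\{\langle q,x\rangle-p\}$ on $[0,1]^d$. Its members are convex, nondecreasing, $1$-Lipschitz and $[0,1]$-valued. The allocation chosen at $x$ is a subgradient of $u_M$ at $x$. Each $v_r$ in (3) belongs to $\mathcal V$.

Bronshtein's theorem on bounded Lipschitz convex functions [2] (see also [10]) gives
$$\log\mathcal N(\mathcal V,\rho)\le C_d\,\rho^{-d/2},\qquad0<\rho\le1.\tag{4}$$
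The nets may be taken inside $\mathcal V$.

We use the Hellinger distance $h^2(\mu,\nu)=\int(\sqrt{d\mu}-\sqrt{d\nu})^2$. It satisfies $d_{\rm TV}\le h$, and $h^2$ is subadditive over products. For bounded $F$,
$$|\mu F-\nu F|\le2h(\mu,\nu)\sqrt{\mu F^2}+h^2(\mu,\nu)\|F\|_\infty.\tag{5}$$
To see this, write $a-b=2\sqrt a(\sqrt a-\sqrt b)-(\sqrt a-\sqrt b)^2$ and apply Cauchy–Schwarz.

In both theorems $\mathbb E\mu=P$, and hence $\mathbb E\,\mathrm{Rev}(\mu)\ge\mathrm{Rev}(P)$. Let $M$ be optimal for $\mu$. Lemma 1 gives
$$\mathrm{Rev}(M^\delta,P)\ge PT_\delta-2\delta\ge\mathrm{Rev}(\mu)-|\mu T_\delta-PT_\delta|-2\delta.$$
Therefore
$$\mathrm{Rev}(P)-\mathbb E\,\mathrm{Rev}(M^\delta,P)\le2\delta+\mathbb E|\mu T_\delta-PT_\delta|.\tag{6}$$
In Sections 6 and 7, we put $\delta_k=2^{-k}$ and abbreviate $T_{\delta_k}$ to $T^{(k)}$.

For the lower bounds, we place independent uniform signs $\sigma_z$ on a family of laws $P_\sigma$. Revenue is linear in the law, so a learner's expected revenue equals its expected revenue under the posterior mean of $P_\sigma$. We write $m_z=\mathbb E[\sigma_z\mid\text{data}]$. Then $\mathbb E|m_z|$ is the total variation distance between the laws of the data given $\sigma_z=1$ and given $\sigma_z=-1$.

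## 6 Proof of Theorem 1, Upper Bound

A *grid* is a finite subset of $[0,1]$ containing $0$ and $1$. Its *cells* are the open intervals between consecutive points. A grid is *$(\delta,A)$-fine* for a law $\nu$ if every cell $I=(z,z')$ satisfies
$$|I|\le\delta,\qquad\nu(I)\le A\delta\big(\nu([z',1])+1/d\big).$$

Given one grid for each coordinate, round each $x_i$ independently to one of its two neighboring grid points, preserving its mean. Grid points stay fixed. Let $Rf(x)$ be the expectation of $f$ at the rounded point.

**Lemma 3.**

1. *Every law on $[0,1]$ has grids $Z^1\subseteq Z^2\subseteq\cdots$ such that $Z^k$ is $(\delta_k,1)$-fine and $|Z^k|\le C2^k\log(2d)$.*
2. *Suppose that $\nu=\bigotimes_i\nu_i$ and that the $i$th grid is $(\delta,A)$-fine for $\nu_i$. Then every $v\in\mathcal V$ satisfies $Rv\ge v$ and $\nu(Rv-v)\le2A\delta^2$.*

We first deduce the upper bound from this lemma. We may assume that $d\log n\le n/16$, since otherwise the claim is trivial. Choose $J\ge1$ with
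$$\sqrt{d\log n/n}\le\delta_J<2\sqrt{d\log n/n},$$
and use the discount $\delta_J$.

Take the grids $Z_i^k$ that Lemma 3 provides for the true marginals $P_i$. They are used only in the analysis. Let $R_k$ be the corresponding operators. For a product law $\nu$, let $\nu^k$ be the law of the rounded point, so that $\nu^kf=\nu(R_kf)$. The grids are nested, so $R_kR_{k-1}=R_{k-1}$.

**The grids are also fine for the sample.** Consider all cells $(z,z')$ and all intervals $[z',1]$, over all coordinates and all levels $k\le J$. There are at most $Cn^2$ of them. By Chernoff's bounds, there is an event $\mathcal E$ of probability at least $1-1/n$ on which each such interval $B$ satisfies
$$\mu_i(B)\le2P_i(B)+C\frac{\log n}n,\qquad P_i(B)\le2\mu_i(B)+C\frac{\log n}n.$$
Since $\log n/n\le\delta_J/d$, each $Z_i^k$ is $(\delta_k,C)$-fine for $\mu_i$ on $\mathcal E$.

Lemma 3 and (3) now give, on $\mathcal E$,
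$$|\nu^kT^{(j)}-\nu T^{(j)}|\le C\delta_k^2/\delta_j\qquad\text{for }\nu\in\{\mu,P\},\quad j,k\le J.\tag{7}$$

**The chain.** Define
$$F_1=T^{(1)},\qquad F_k=T^{(k)}-R_{k-1}T^{(k-1)}\quad(k\ge2).$$
Because $\nu^kR_{k-1}f=\nu^{k-1}f$, the following sum telescopes:
$$(\mu^J-P^J)T^{(J)}=\sum_{k=1}^J(\mu^k-P^k)F_k.\tag{8}$$
We have $|F_k|\le2$. We claim that on $\mathcal E$,
$$\mu^k|F_k|\le C\delta_k.\tag{9}$$
This is immediate for $k=1$. For $k\ge2$,
$$|F_k|\le\big(T^{(k-1)}-T^{(k)}\big)+\big|R_{k-1}T^{(k-1)}-T^{(k-1)}\big|.$$
By (7) and Lemma 1, the first term has $\mu^k$-integral at most
$$\mu\big(T^{(k-1)}-t_M\big)+C\delta_k\le C\delta_k.$$

For the second term, write $T^{(k-1)}=(v'-v)/\delta_{k-1}$ with $v,v'\in\mathcal V$. The function $R_{k-1}v-v$ is nonnegative, and
$$\mu^k(R_{k-1}v-v)=\mu^{k-1}v-\mu^kv\le\mu^{k-1}v-\mu v\le C\delta_k^2.$$
The same holds for $v'$. This proves (9).

**The complexity of each level.** The mass $\mu_i^k(z)$ is an average of $n$ independent $[0,1]$-valued variables with mean $P_i^k(z)$. Its variance is thus at most $P_i^k(z)/n$. Using $(\sqrt a-\sqrt b)^2\le(a-b)^2/b$ and subadditivity, we get
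$$\mathbb E\,h^2(\mu^k,P^k)\le\sum_{i=1}^d\frac{|Z_i^k|}n\le\frac{Cd\log(2d)}{n\,\delta_k}.\tag{10}$$

By (9), $\mu^kF_k^2\le C\delta_k$ on $\mathcal E$. Apply (5) to each term of (8), and use (7) with $j=k=J$. This yields
$$\mathbb E\big|\mu T^{(J)}-PT^{(J)}\big|\le\frac2n+C\delta_J+C\sum_{k=1}^J\left(\sqrt{\frac{d\log(2d)}n}+\frac{d\log(2d)}{n\,\delta_k}\right).$$
Since $J\le C\log n$ and $d\le n$, the right side is at most $C\sqrt{d/n}\,(\log n)^{3/2}$. The upper bound follows from (6). ∎

### 6.1 Proof of Lemma 3

For the first part, let $S(x)=1/d+\nu([x,1])$. This function is nonincreasing and left-continuous. Let $Z^k$ consist of the multiples of $2^{-k}$ in $[0,1]$, together with the points
$$\max\{x\in[0,1]:S(x)\ge\ell\},\qquad\ell=\frac{\exp(j2^{-k-1})}d\le1+\frac1d,\quad j=0,1,\dots$$
These grids are nested and have the stated size.

If $x$ lies in a cell $(z,z')$, then $S(x)<\exp(2^{-k-1})S(z')$. Otherwise some level $\ell$ would lie in $(S(z'),S(x)]$, and the corresponding grid point would lie in $[x,z')$. Letting $x\downarrow z$ gives $\nu((z,z'))\le2^{-k}S(z')$.

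For the second part, $Rv\ge v$ is Jensen's inequality. Let $\nu_i'$ be the rounded marginal, and set
$$\nu_{i,s}=(1-s)\nu_i+s\nu_i',\qquad\nu_s=\bigotimes_i\nu_{i,s}\qquad(0\le s\le1).$$
Fix a Borel choice $q(x)\in Q$ of subgradients of $v$. Integrate $v$ and $q_i$ over all coordinates except the $i$th, using $\nu_s$. This gives a convex function $\varphi_i$ of one variable and a nondecreasing subgradient $\psi_i$ of it, with values in $[0,1]$. Moreover,
$$\frac{d}{ds}\nu_sv=\sum_i(\nu_i'-\nu_i)\varphi_i.$$

On a cell $(z,z')$, the linear interpolant of $\varphi_i$ exceeds $\varphi_i$ by at most $\delta(\psi_i(z')-\psi_i(z))$. Also, $\nu_{i,s}([z',1])\ge\nu_i([z',1])$, since rounding never moves a point of $[z',1]$ below $z'$. Therefore
$$
\begin{aligned}
(\nu_i'-\nu_i)\varphi_i
&\le A\delta^2\sum_{(z,z')}\Big(\nu_{i,s}([z',1])+\frac1d\Big)\big(\psi_i(z')-\psi_i(z)\big)\\
&\le A\delta^2\Big(\nu_{i,s}\psi_i+\frac1d\Big)=A\delta^2\Big(\nu_sq_i+\frac1d\Big).
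\end{aligned}
$$
The second inequality follows by telescoping the increments of $\psi_i$. Sum over $i$, use $\sum_iq_i\le1$, and integrate over $s$. ∎

## 7 Proof of Theorem 2, Upper Bound

Choose $J\ge1$ with $\delta_J\le n^{-1/d}<2\delta_J$, and use the discount $\delta_J$. For any menu, define
$$g_1=T^{(1)},\qquad g_j=T^{(j-1)}-T^{(j)}=\frac{v_{1-2\delta_j}-2v_{1-\delta_j}+v_1}{2\delta_j}\quad(j\ge2).$$
Then $T^{(J)}=g_1-\sum_{j=2}^Jg_j$.

Let $\mathcal G_j$ be the class of functions $g_j$ as the menu varies. By Lemma 1, its members take values in $[0,2]$. By (4),
$$1+\log\mathcal N(\mathcal G_j,\eta)\le C_d(\delta_j\eta)^{-d/2},\qquad0<\eta\le1.$$
For the empirically optimal menu, Lemma 1 also gives $P_ng_j\le4\delta_j$.

Apply Lemma 2 to $\mathcal G_j$ with $K=2J-j$, so that $\eta_K=\delta_J^2/\delta_j$. The remainders $2\eta_K$ sum over $j$ to at most $4\delta_J$. Hence
$$\mathbb E\big|(P_n-P)T^{(J)}\big|\le4\delta_J+C_d\sum_{j=1}^J\sum_{k=0}^{2J-j}(a_{jk}+b_{jk}),$$
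where
$$a_{jk}=\sqrt{\frac{\eta_k\min\{\eta_k,\delta_j\}}{n(\delta_j\eta_k)^{d/2}}},\qquad b_{jk}=\frac{\eta_k}{n(\delta_j\eta_k)^{d/2}}.$$

Suppose that $d\ge3$. Since $\min\{\eta,\delta\}\le\eta^{1/3}\delta^{2/3}$,
$$a_{jk}\le n^{-1/2}\eta_k^{2/3-d/4}\delta_j^{1/3-d/4}.$$
The power of $\eta_k$ is negative both here and in $b_{jk}$. Each sum over $k$ is therefore at most a constant times its last term:
$$\sum_ka_{jk}\le C_d\,n^{-1/2}\delta_J^{4/3-d/2}\delta_j^{-1/3},\qquad\sum_kb_{jk}\le C_d\,\frac{\delta_J^{2-d}}{n\,\delta_j}.$$
Summing over $j$ gives
$$C_d\big(n^{-1/2}\delta_J^{1-d/2}+n^{-1}\delta_J^{1-d}\big)\le C_d\,n^{-1/d}.$$

If $d=2$, then $a_{jk}\le n^{-1/2}$ and $b_{jk}\le Cn^{-1/2}$, and there are $O(\log^2n)$ terms. In both cases, (6) completes the proof. ∎

## 8 Proofs of Lemmas 1 and 2

### 8.1 Proof of Lemma 1

The entry chosen at full price remains available after the discount. Thus $v_{1-\delta}\ge v_1+\delta t_M$, which gives $T_\delta\ge t_M$. The function $r\mapsto v_r(x)$ is convex, so $T_\delta$ is nondecreasing in $\delta$.

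Let $p$ be the undiscounted price of the entry chosen from $M^\delta$. Then $v_1\ge v_{1-\delta}-\delta p$, and hence
$$T_\delta\le p=\frac{t_{M^\delta}}{1-\delta}\le2.$$

Finally, if $M$ is optimal for $\mu$, then $(1-\delta)\mu T_\delta\le\mu t_{M^\delta}\le\mu t_M$. Rearranging gives $\mu(T_\delta-t_M)\le\delta\,\mu T_\delta\le2\delta$. ∎

### 8.2 Proof of Lemma 2

Fix a function $f$ with $|f|\le B$. Bernstein's inequality for $f^2$ shows that $Pf^2\le2P_nf^2+CB^2y/n$ with probability at least $1-e^{-y}$. Combining this with Bernstein's inequality for $f$, we have, with probability at least $1-3e^{-y}$,
$$|P_nf-Pf|\le C\Big(\sqrt{\frac{y\,P_nf^2}n}+\frac{By}n\Big).$$
Now let $\mathcal F$ be a set of at most $e^L$ such functions, with $L\ge1$. A union bound and integration of the tail give
$$\mathbb E\max_{f\in\mathcal F,\ P_nf^2\le s^2}|P_nf-Pf|\le C\Big(s\sqrt{\frac Ln}+\frac{BL}n\Big),\tag{11}$$
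where an empty maximum is zero.

For $g\in\mathcal G$, let $\tilde g_k$ be its approximation in a minimal $\eta_k$-net. Put $g^{[k]}=(\tilde g_k-\eta_k)_+$ and $g^{[-1]}=0$. Then
$$(g-2\eta_k)_+\le g^{[k]}\le g.$$
The increment $f_k=g^{[k]}-g^{[k-1]}$ therefore satisfies $|f_k|\le\min\{g,4\eta_k\}$. It ranges over a fixed set of at most $e^{2L_k}$ functions. If $P_ng\le\delta$, then
$$P_nf_k^2\le16\,\eta_k\min\{\eta_k,\delta\}.$$
Finally, $0\le g-\sum_{k=0}^Kf_k\le2\eta_K$. Applying (11) at each level proves the lemma. ∎

## 9 Proof of Theorem 1, Lower Bound

We construct a product law under which many item pricings are optimal among all menus, and then perturb it to break the ties. Set
$$p=\frac1{2d},\qquad\beta=(1-p)^d\ge\frac12,\qquad a=\frac1{1+\beta},$$
and let $0<\kappa\le1/2$. For $\sigma\in[-1,1]^d$, put $p_i=p(1+\kappa\sigma_i)$. Under $P_\sigma$ the coordinates are independent, and
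$$x_i=\begin{cases}1&\text{with probability }p_i,\\ a&\text{with probability }(1-p_i)p,\\ 0&\text{with probability }(1-p_i)(1-p).\end{cases}$$

**The unperturbed law.** We claim that $\mathrm{Rev}(P_0)\le1-\beta$. Fix a menu with utility $u$ and payment $t$. For nonempty $I\subseteq[d]$, let $\pi_I=p^{|I|}(1-p)^{d-|I|}$.

The event $\{i:x_i=1\}=I$ has probability $\pi_I$. On this event, $t(x)\le1-u(x)\le1-u(\mathbf1_I)$.

The type $a\mathbf1_I$ has probability $\beta\pi_I$. If it chooses the allocation $q$, then $t(a\mathbf1_I)\le a\langle q,\mathbf1_I\rangle$. Consequently,
$$u(\mathbf1_I)\ge\langle q,\mathbf1_I\rangle-t(a\mathbf1_I)\ge\beta\,t(a\mathbf1_I).$$
The zero type pays nothing. The revenue is thus at most
$$\sum_{I\ne\emptyset}\pi_I\big(1-u(\mathbf1_I)+\beta t(a\mathbf1_I)\big)\le1-\beta.$$

**A seller who knows $\sigma$.** Let $\sigma$ be uniform on $\{-1,1\}^d$. Price the items in $S=\{i:\sigma_i=-1\}$ at $a$, and the others at $1$. Write $B_S=\prod_{i\in S}(1-p_i)$ and $B=B_{[d]}$.

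The buyer pays $a$ if some item in $S$ has value $1$. Failing that, the buyer pays $1$ if another item has value $1$. Failing both, the buyer pays $a$ if some item in $S$ has value $a$. The revenue is therefore
$$a(1-B_S)+(B_S-B)+aB\big(1-(1-p)^{|S|}\big).$$
By independence of the signs, $\mathbb EB=\beta$ and $\mathbb EB_S=(1-p/2+p\kappa/2)^d$, while
$$\mathbb E\big[B(1-p)^{|S|}\big]=\big((1-p)(1-p/2)-p^2\kappa/2\big)^d\le\beta(1-p/2)^d.$$
Using $1-a=a\beta\ge1/3$, we obtain
$$\mathbb E\,\mathrm{Rev}(P_\sigma)\ge1-\beta+a\beta\big[(1-p/2+p\kappa/2)^d-(1-p/2)^d\big]\ge1-\beta+\frac\kappa{16}.$$

**A learner.** The signs are independent given the data, and each marginal is affine in its sign. The posterior mean of $P_\sigma$ is therefore $P_m$. Since payments lie in $[0,1]$, any menu earns under $P_m$ at most
$$\mathrm{Rev}(P_0)+d_{\rm TV}(P_m,P_0)\le1-\beta+p\kappa\sum_i|m_i|.$$
The two possible laws of one coordinate have squared Hellinger distance at most $Cp\kappa^2$. Hence $\mathbb E|m_i|\le C\kappa\sqrt{np}$.

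The regret is thus at least $\kappa/16-C\kappa^2\sqrt{n/d}$. Taking $\kappa=c\min\{1,\sqrt{d/n}\}$ completes the proof. ∎

## 10 Proof of Theorem 2, Lower Bound

Constants in this section may depend on $Q$ and $d$. Write $H(x)=\max_{q\in Q}\langle q,x\rangle$. We first build laws whose optimal utility functions can be perturbed freely on an open set.

### 10.1 A family of optimal menus

Let $S\in[1/2,3/2]$ satisfy $\Pr(S\ge r)=1/(2r)$ on that interval. It has density $1/(2r^2)$ and an atom of mass $1/3$ at $3/2$.

Fix $\theta\in[0,2/3]^d$ and a menu with utility $u$ and payment $t$. Put $g(r)=u(r\theta)$. For almost every $r$,
$$t(r\theta)=rg'(r)-g(r),\qquad\text{so that}\qquad\Big(\frac{g(r)}r\Big)'=\frac{t(r\theta)}{r^2}.$$
If $q$ is the allocation chosen at $3\theta/2$, integration gives
$$\mathbb E\,t(S\theta)=\tfrac12\langle q,\theta\rangle-u(\theta/2)\le\tfrac12H(\theta).\tag{12}$$

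Let $\theta_0=(1/2,\dots,1/2)$, and fix $q_0$ in the interior of $Q$. Put $b=H(\theta_0)$ and $a=\langle q_0,\theta_0\rangle$, so that $0<a<b$. Choose $0<\gamma<\min\{a,b-a\}/2$, and define
$$w(y)=\gamma+\langle q_0,y-\theta_0\rangle+\|y-\theta_0\|^2.$$
The tangent plane $\ell$ of $w$ at $\theta_0$ satisfies
$$\ell(0)<0,\qquad\ell(\theta_0/2)<0,\qquad\ell(\theta_0)>0=H(\theta_0)-b,\qquad\ell(3\theta_0/2)<H(3\theta_0/2)-b.$$

For a smooth convex function $\tilde w$ on a closed ball $B$ centered at $\theta_0$, consider the menu
$$M_{\tilde w}=\{(0,0)\}\cup(Q\times\{b\})\cup\big\{\big(\nabla\tilde w(y),\,\langle\nabla\tilde w(y),y\rangle-\tilde w(y)\big):y\in B\big\}.$$
The inequalities above are strict. We can therefore fix a small ball $B$ such that the following hold whenever $\tilde w$ is close enough to $w$ in $C^1(B)$:

- All allocations of $M_{\tilde w}$ lie in $Q$, and all prices are nonnegative.
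- The buyer's utility equals $\tilde w$ on $B$.
- For $\theta\in B$, the utility at $\theta/2$ is zero, and the type $3\theta/2$ chooses from $Q\times\{b\}$.

In particular, $M_{\tilde w}$ attains equality in (12) for every $\theta\in B$.

### 10.2 The perturbed laws

Fix a small constant $\rho>0$, and let $0<\delta\le\rho$. Define
$$\Theta=\{\theta\in\theta_0+\delta\mathbb Z^d:\ \theta_d=1/2,\ \|\theta-\theta_0\|_\infty\le\rho\},\qquad\Sigma=\{s\in1+2\delta\mathbb Z:\ |s-1|\le\rho\}.$$
Each $z=(\theta,s)\in\Theta\times\Sigma$ indexes the *cell* $\{r\theta:|r-s|<\delta\}$. There are $N\asymp\delta^{-(d-1)}$ rays and $D\asymp\delta^{-d}$ cells. For small $\rho$, the centers and endpoints of all cells lie in $B$, and distinct ones are at distance at least $\delta/2$.

Under $P_\sigma$, draw $\theta$ uniformly from $\Theta$ and output $S\theta$, where now
$$\Pr(S\ge r\mid\theta)=\frac1{2r}+\kappa\sum_{s\in\Sigma}\sigma_{(\theta,s)}\frac{(\delta-|r-s|)_+}r,\qquad\frac12\le r\le\frac32.$$
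The density of $S$ changes by a factor $1+O(\kappa)$. Thus this defines a law for all $\kappa\le\kappa_0$, where $\kappa_0$ is a small constant. Each cell has mass of order $1/D$, and that mass does not depend on $\sigma$.

Define the second differences
$$\Delta_zu=u((s+\delta)\theta)-2u(s\theta)+u((s-\delta)\theta).$$
Along a ray, $dt=r\,dg'$ as measures. Integration by parts therefore gives, for every menu $M$,
$$\mathrm{Rev}(M,P_\sigma)=\mathrm{Rev}(M,P_0)+\frac\kappa N\sum_z\sigma_z\Delta_zu_M.\tag{13}$$
Each $u\in\mathcal V$ is convex along rays, with slopes in $[0,1]$. Hence
$$0\le\Delta_zu\le\delta,\qquad\sum_z\Delta_zu\le N\delta\le C\delta^2D.\tag{14}$$

### 10.3 A seller who knows $\sigma$

Let $\chi$ be a smooth function supported in the open ball of radius $1/4$, with $\chi(0)=1$. Set
$$w_\sigma(y)=w(y)-\alpha\delta^2\sum_{z=(\theta,s)}\sigma_z\,\chi\Big(\frac{y-s\theta}\delta\Big).$$
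The bumps have disjoint supports. For a small constant $\alpha>0$, the function $w_\sigma$ is therefore convex and as close to $w$ in $C^1(B)$ as Section 10.1 requires. By (12), the menu $M_{w_\sigma}$ is optimal for $P_0$.

Moreover, $\Delta_zw_\sigma=\Delta_zw+2\alpha\delta^2\sigma_z$. Averaging (13) over uniform signs gives
$$\mathbb E\,\mathrm{Rev}(P_\sigma)\ge\mathrm{Rev}(P_0)+\frac\kappa N\cdot2\alpha\delta^2D.\tag{15}$$

### 10.4 A learner

By (13), the expected revenue of any learner is at most $\mathrm{Rev}(P_0)+\kappa W/N$, where
$$W=\mathbb E\sup_{u\in\mathcal V}\sum_zm_z\Delta_zu.$$
In view of (15), it is enough to arrange that
$$W\le\alpha\delta^2D.\tag{16}$$
The regret is then at least $\kappa\alpha\delta^2D/N\ge c\kappa\delta$.

Condition on the cell, if any, that contains each observation. The law of these labels does not depend on $\sigma$. Given the labels, the $m_z$ are independent and centered, with $|m_z|\le1$. If a cell contains $n_z$ observations, Hellinger subadditivity bounds the conditional mean of $|m_z|$ by $C\kappa\sqrt{n_z}$. Consequently,
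$$\mathbb E|m_z|\le C\kappa\sqrt{n/D}.\tag{17}$$

**The case $d=2$.** Take $\delta=\rho$, so that $D$ is a constant. By (14) and (17), $W\le C\kappa\sqrt n$. Thus (16) holds with $\kappa=c/\sqrt n$, and the regret is at least $c/\sqrt n$.

**The case $d\ge3$.** Take $\kappa=\kappa_0$. We chain once more, again bounding variances through $L_1$ sizes.

For $k\ge k_0$, let $\pi_ku$ approximate $u$ in a $2^k\delta^2$-net of $\mathcal V$ chosen inside $\mathcal V$. Stop at the first $k$ with $2^k\delta^2\ge1$, where we take $\pi_ku=0$. By (14), the vector $y_z=\Delta_z(\pi_ku-\pi_{k+1}u)$ satisfies
$$\|y\|_\infty\le C2^k\delta^2,\qquad\|y\|_1\le C\delta^2D,\qquad\text{and hence}\qquad\|y\|_2^2\le C2^k\delta^4D.$$
By (4), the number of possible vectors $y$ has logarithm at most $C2^{-kd/2}D$. Hoeffding's maximal inequality, applied conditionally on the labels, gives
$$\mathbb E\max_y\sum_zm_zy_z\le C2^{-k(d-2)/4}\delta^2D.$$

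The remainder $u-\pi_{k_0}u$ contributes at most $4\cdot2^{k_0}\delta^2\sum_z\mathbb E|m_z|$. Summing over $k$ and using (17), we get
$$W\le C\delta^2D\Big(2^{-k_0(d-2)/4}+2^{k_0}\sqrt{n\delta^d}\Big).$$
First choose the constant $k_0$ large. Then set $\delta=c_1n^{-1/d}$ with $c_1$ small. This gives (16), so the regret is at least $c\,n^{-1/d}$. ∎
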